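\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{fullpage}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{corollary}{Corollary}
\numberwithin{corollary}{section}
\newtheorem{conjecture}{Conjecture}
\numberwithin{conjecture}{section}
\numberwithin{equation}{section}

\newcommand{\mass}{\operatorname{mass}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb{Z}}

\title{A mass formula for finite modules\\ over plane curve singularities}
\author{Claude}
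\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Hall (1938) showed that the sum of $1/|\Aut M|$ over all finite modules $M$ over a discrete valuation ring is an infinite product. Huang and Jiang (2023) computed the same sum for the singularities $y^2=x^n$ and found the products of Rogers, Ramanujan, Andrews and Gordon. Huang, Jiang and Oblomkov (2026) conjectured a product for $y^a=x^b$. The sum for a general plane curve singularity was not known.

Sergel (2017) proved the Square Paths Conjecture by sorting paths according to their diagonals and then changing which diagonal is the main one. We make a similar shift in periodic chains of lattices. As a result we express the sum as an explicit product of theta functions for every reduced plane curve singularity over every finite field, and for every reduced order $\Z_p[\alpha]$. This also gives the asymptotic number of commuting matrix points on any absolutely irreducible plane curve.
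\end{abstract}

\section{Introduction}

The subject of this paper is a weighted count of finite modules. The \emph{mass} of a ring $R$ is
$$
\mass(R)=\sum_M \frac{1}{|\Aut_R M|},
$$
where $M$ runs over the isomorphism classes of finite $R$-modules. We determine it for all plane curve singularities.

Write $(z;q)_r=(1-z)(1-zq)\cdots(1-zq^{r-1})$ and $\theta(z;q)=(z;q)_\infty(q/z;q)_\infty$. If $R$ is a discrete valuation ring whose residue field has $1/q$ elements, then $\mass(R)=1/(q;q)_\infty$. This is due to Hall \cite{Hall}, and it supplies the normalizing constant in the heuristics of Cohen and Lenstra \cite{CL}. Most singular rings have no usable classification of finite modules, so one cannot evaluate the sum term by term.

Huang \cite{Huang} treated the node. Huang and Jiang \cite{HJ} treated all the curves $y^2=x^n$, and Chern and Huang \cite{CH} studied the remaining quadratic orders. For the cusp, the answer in \cite{HJ} is Hall's product times the Rogers--Ramanujan product $1/\theta(q;q^5)$. These results raise the problem of finding the mass of an arbitrary plane curve singularity, and of deciding whether it is always a modular product. Huang, Jiang and Oblomkov \cite{HJO} took up the singularities of torus knots. They wrote the mass as a multiple $q$-series and predicted that it is given by a character of a $W$-algebra. In our notation the product is as follows.

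\begin{conjecture}[Huang--Jiang--Oblomkov]\label{conj:HJO}
Let $a,b$ be coprime and let $k$ be a field with $1/q$ elements. Let $\|m\|$ be the distance from $m$ to $(a+b)\Z$. Then
$$
\mass\big(k[[t^a,t^b]]\big)=\frac{1}{(q;q)_\infty}\prod_{i\ge1,\ (a+b)\nmid i}(1-q^i)^{\,1-\min(a,\,b,\,\|ai\|)}.
$$
\end{conjecture}

We recall later work of Huang, Lau and Ono on this family, which we have not been able to consult, so we claim no priority for Conjecture \ref{conj:HJO} itself. Our goal is the general problem. To our knowledge, no product has been proved or proposed for any branch with two or more Puiseux pairs.

Call a ring $R$ \emph{planar} if it is a reduced complete Noetherian local ring of dimension one, its residue field $k$ is finite, and its maximal ideal is generated by two elements. Equivalently, $R=P/(F)$, where $P$ is a complete regular local ring of dimension two with finite residue field and $F$ is a squarefree nonunit. The germs $k[[x,y]]/(F)$ are planar, and so are the local factors of any reduced order $\Z_p[\alpha]$. The \emph{branches} of $R$ are its quotients by minimal primes. We write $\widetilde R$ for the normalization, and we always put $q=1/|k|$.

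Our formula is read off from a resolution. Let $R$ be a planar domain with maximal ideal $(x,y)$, where $xy\neq0$. There are unique coprime $a,b\ge1$ such that $w=y^a/x^b$ is a unit of $\widetilde R$. Choose integers with $a\alpha+b\beta=1$ and put
\begin{equation}\label{eq:step}
u=x^\alpha y^\beta,\qquad R'=R[u,w],\qquad\text{so that}\qquad x=u^aw^{-\beta},\quad y=u^bw^{\alpha}.
\end{equation}
The ring $R'/uR'$ is a quotient of $k[w]$. Hence $R'$ is planar, and its maximal ideal is generated by $u$ and one more element. Let $f$ be the degree of its residue field over $k$. We call the passage from $(R,x)$ to $(R',u)$ a \emph{step} of type $(a,b,f)$.

Repeat this until the distinguished element generates the maximal ideal. The process ends. Indeed $R'$ contains $y/x$ or $x/y$, so $R'\ne R$ unless $R$ is a valuation ring, and then at most one more step is needed. If the steps have types $(a_i,b_i,f_i)$ for $1\le i\le s$, define
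$$
q_0=q,\quad \nu_0=1,\qquad q_i=q_{i-1}^{f_i},\quad \nu_i=a_i\nu_{i-1}+b_i,\quad p_i=q_{i-1}^{\nu_i}.
$$
Finally, let
$$
\Pi_{a,\nu}(q)=(q^\nu;q^\nu)_\infty^{\,a-1}\prod_{0\le i<j<a}\theta\big(q^{\lfloor j\nu/a\rfloor-\lfloor i\nu/a\rfloor};q^\nu\big).
$$

\begin{theorem}\label{thm:main}
The mass of a planar ring is the product of the masses of its branches. The mass of a planar domain is $\mu_s$, where $\mu_0=1/(q;q)_\infty$ and
$$
\mu_i=\Big(\mu_{i-1}^{\,a_i}\;\Pi_{a_i,\nu_i}(q_{i-1})\Big)^{f_i}\;\frac{(p_i;p_i)_\infty^{f_i}}{(p_i^{f_i};p_i^{f_i})_\infty}.
$$
\end{theorem}

There is no hypothesis on the characteristic or on ramification. For example, let $R=k[[t^4,t^6+t^7]]$ with $|k|$ odd, and let $x=t^4$. The first step has type $(2,3,1)$ and gives $R'=k[[t]]$ with $u=t^2+t^3$. The second has type $(2,1,1)$. So $\nu_1=5$, $\nu_2=11$, and
$$
\mass(R)=\frac{(q^5;q^5)_\infty^2\,\theta(q^2;q^5)^2\;(q^{11};q^{11})_\infty\,\theta(q^5;q^{11})}{(q;q)_\infty^4}.
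$$

Our strategy resembles Sergel's proof of the Square Paths Conjecture \cite{Sergel}. She fixes the contents of the diagonals of a labeled path, so that the remaining choices involve only neighboring diagonals, and she then moves the main diagonal at a known cost. In Section \ref{sec:chains} we work with periodic chains of lattices, whose layers play the part of the diagonals. We show that the main diagonal can be moved at no cost. In Section \ref{sec:shift} we use repeated shifts to pass from $R$ to $R'$ by a universal linear map. In Section \ref{sec:dyck} a product formula with one factor per diagonal identifies this map in terms of Dyck paths. In Section \ref{sec:limit} one more shift turns the Dyck paths into a determinant, whose limit is a product.

We actually obtain more than Theorem \ref{thm:main}. Theorem \ref{thm:finite} gives an exact formula in each finite rank, of which the mass is the limit. We do not determine the finer series that records the length of $M$.

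Several of our ingredients have precedents. In rank one and for tame ramification, Theorem \ref{thm:step} amounts to Waldspurger's recursion for orbital integrals \cite{Wald}, in the form given by Kivinen and Tsai \cite{KT}. Counts of lattices of higher rank are the subject of conjectures of Cherednik and Philipp \cite{CP}. The argument of Section \ref{sec:shift} is related to DeBacker's descent \cite{DeBacker}. For a single step, the sums and products of Section \ref{sec:limit} are of the kind found for cylindric partitions by Gessel and Krattenthaler \cite{GK} and Borodin \cite{Borodin}.

\section{Diagonals for chains of lattices}\label{sec:chains}

In this section $R$ is a planar ring with maximal ideal $(x,y)$, where $x$ is not a zero divisor. Its total quotient ring $E$ is a product of local fields. Fix $r\ge1$, and let $V=E^r$ and $G=\GL_r(E)$. A \emph{lattice} is a finitely generated $R$-submodule that spans $V$. The index $[\Lambda:\Lambda']$ of any two lattices is the ratio of their volumes. Every lattice can be moved by $G$ so that $\widetilde R\Lambda=\widetilde R^r$, and then it contains $\mathfrak c\widetilde R^r$, where $\mathfrak c$ is the conductor. So $G$ has finitely many orbits on lattices.

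Let $\rho=(\rho_0,\dots,\rho_{c-1})$ be a list of nonnegative integers and let $d\ge0$. A \emph{chain of type} $(\rho,d)$ is a sequence of lattices $\Lambda=(\Lambda_j)_{j\in\Z}$ with
$$
\Lambda_j\supseteq\Lambda_{j+1},\qquad x\Lambda_j=\Lambda_{j+c},\qquad y\Lambda_j\subseteq\Lambda_{j+d},
$$
such that $\Lambda_j/\Lambda_{j+1}$ has length $\rho_{j\bmod c}$. We call this quotient the $j$-th \emph{diagonal}, and we call $d/c$ the \emph{slope}. For example, take $R=k[[t^2,t^3]]$, $x=t^2$, $y=t^3$ and $r=1$. Then $\Lambda_j=x^jR$ has type $((2),0)$, and $\Lambda_j=t^jk[[t]]$ has type $((1,1),3)$.

To count chains we single out one index $l$, which takes the place of the deviation in \cite{Sergel}. Give $\Mat_r(R)$ additive volume $1$, and give $G$ the Haar measure $d\gamma=|\det\gamma|^{-r}d^+\gamma$. The integral in the next proof is the usual one for zeta functions of orders \cite{BR,HJ}.

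\begin{theorem}\label{thm:shift}
Let $\varphi$ be a $G$-invariant function on the chains of a given type. For every $l\in\Z$,
$$
\sum_{\Lambda:\ \Lambda_l\subseteq R^r}\frac{\varphi(\Lambda)}{[R^r:\Lambda_l]^{r}}
=\sum_{\Lambda \bmod G}\frac{\varphi(\Lambda)}{\vol(G_\Lambda)},
$$
where $G_\Lambda$ is the stabilizer of $\Lambda$. In particular, the left side does not depend on $l$.
\end{theorem}

\begin{proof}
The orbit of $\Lambda$ contributes
$$
\frac{\varphi(\Lambda)}{\vol(G_\Lambda)\,[R^r:\Lambda_l]^r}\int_{\gamma\Lambda_l\subseteq R^r}|\det\gamma|^r\,d\gamma
$$
to the left side. The integral is the additive volume of the set of matrices whose rows lie in the dual lattice $\Hom_R(\Lambda_l,R)$. The hypersurface ring $R$ is Gorenstein, so duality inverts indices. Hence the integral equals $[R^r:\Lambda_l]^r$.
\end{proof}

We write $\langle\varphi\rangle$ for this number, and $\langle\rho,d\rangle$ when $\varphi=1$. Choosing $l$ among the members that are kept gives the following rule.

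\begin{corollary}\label{cor:forget}
Suppose that we delete a periodic set of members from each chain and renumber the rest. Then $\langle\varphi\rangle=\langle\varphi'\rangle$, where $\varphi'(\Lambda')$ is the sum of $\varphi$ over the chains that yield $\Lambda'$.
\end{corollary}

Let $\Sym=\bigoplus_n\Sym_n$ be the ring of symmetric functions in $z_0,z_1,\dots$ over $\mathbb C$. For a finite module $W$ over a discrete valuation ring, let $\fl(W)$ be the sum of $\prod_j z_j^{\operatorname{length}(U^j/U^{j+1})}$ over all flags of submodules $W=U^0\supseteq U^1\supseteq\cdots$ that reach $0$. This is a symmetric function, and it depends only on $q$ and on the partition that gives the type of $W$ \cite[Ch.~II]{Mac}. The ring $R/xR$ is a quotient of a discrete valuation ring, so we may define
$$
\Phi_r(R,x)=\sum_{\Lambda_0\subseteq R^r}\frac{\fl(\Lambda_0/x\Lambda_0)}{[R^r:\Lambda_0]^r},
\qquad
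Z_r(R)=\sum_{\Lambda_0\subseteq R^r}\frac{1}{[R^r:\Lambda_0]^r}.
$$
The coefficient of $z^\rho$ in $\Phi_r(R,x)$ is $\langle\rho,0\rangle$, and its value at $z=(1,0,0,\dots)$ is $Z_r(R)$. If $R$ is a discrete valuation ring there is only one orbit, and $Z_r(R)=1/(q;q)_r$.

The next lemma is the standard passage to infinite rank, as in \cite{CL,HJ}.

\begin{lemma}\label{lem:limit}
We have $\mass(R)=\lim_{r\to\infty}Z_r(R)$.
\end{lemma}

\begin{proof}
The lattices with $R^r/\Lambda_0\cong M$ correspond to surjections $R^r\to M$ modulo $\Aut M$. Their contribution to $Z_r(R)$ is therefore $1/|\Aut M|$ times the probability that $r$ random elements generate $M$. This probability increases to $1$, and monotone convergence applies.
\end{proof}

\begin{lemma}\label{lem:branches}
Let $R=P/(F_1F_2)$ and $R_i=P/(F_i)$ be planar. Then $Z_r(R)=Z_r(R_1)Z_r(R_2)$. If $P=k[[x,y]]$, then also $\Phi_r(R,x)=\Phi_r(R_1,x)\Phi_r(R_2,x)$.
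\end{lemma}

\begin{proof}
Write $V=V_1\oplus V_2$ and $e=|P/(F_1,F_2)|=[R_1\times R_2:R]$. Our Haar measure on $G$ is $e^{r^2}$ times the product of the measures for $R_1$ and $R_2$. Send a lattice or chain $\Lambda$ to the pair $(\Lambda^1,\Lambda^2)$ formed by its intersection with $V_1$ and its projection to $V_2$. This map is $G$-equivariant. By the orbit formula in Theorem \ref{thm:shift}, it suffices to show that each fiber has $e^{r^2}$ elements.

For single lattices the fiber is $\Hom_P(\Lambda^2,V_1/\Lambda^1)$. The module $\Lambda^2$ has depth one, so it is the cokernel of a square matrix over $P$, say of size $m$. Localizing at the primes of height one shows that its determinant is $F_2^r$ up to a unit. The fiber is the kernel of the transposed matrix on $(V_1/\Lambda^1)^m$. That matrix acts on $V_1^m$ with determinant $F_2^{r^2}$, so the kernel has $[R_1:F_2R_1]^{r^2}=e^{r^2}$ elements.

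Now let $P=k[[x,y]]$ and $K=k((x))$. By the Iwasawa decomposition, the chains of $k[[x]]$-lattices that induce $(\Lambda^1,\Lambda^2)$ are the chains $(1+A)(\Lambda^1\oplus\Lambda^2)$ with $A\in\Hom_K(V_2,V_1)/\mathcal L$. Here $\mathcal L$ consists of the maps that send every $\Lambda^2_j$ into $\Lambda^1_j$. Such a chain is stable under $y$ exactly when $yA-Ay\in\mathcal L$. Take $F_1,F_2$ to be Weierstrass polynomials in $y$. The determinant of $A\mapsto yA-Ay$ is, up to sign, the $r^2$-th power of their resultant. So there are again $e^{r^2}$ solutions.
\end{proof}

\section{Shifting diagonals and slopes}\label{sec:shift}

The purpose of this section is to express the chains of slope $0$ in terms of the chains of the largest possible slope. Fix $k$, coprime $a,b\ge1$ and $N\ge1$, and let $n=aN$. We work in two models at once.

In the \emph{ring model}, $R$ is a planar ring with residue field $k$ and maximal ideal $(x,y)$. We assume that $xy$ is not a zero divisor, that $w=y^a/x^b$ is a unit of $\widetilde R$, and that the ring $R'$ of (\ref{eq:step}) is local, with residue degree $f$. We also assume that $R^r/xR^r$ has length $n$.

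In the \emph{matrix model}, $O=k[[x]]$, $K=k((x))$ and $V=K^n$. Now $y$ varies over the set $\Omega\subset\GL_n(K)$ of matrices whose eigenvalues all have valuation $b/a$, and chains consist of $O$-lattices. For an invariant function $\varphi$ of a matrix and a chain of type $(\rho,d)$, set
$$
\langle\varphi\rangle=\frac1{\vol(\operatorname{Stab}\Lambda)}\int\varphi(y,\Lambda)\,dy.
$$
Here $\Lambda$ is any fixed periodic chain of $O$-lattices with diagonal lengths $\rho$. The integral is over those $y\in\Omega$ for which $\Lambda$ has type $(\rho,d)$, with respect to Haar measure on $\GL_n(K)$. This group is unimodular and transitive on chains with given diagonal lengths, so neither the choice nor the numbering of $\Lambda$ matters. The stabilizer of a chain is transitive on its refinements with given diagonal lengths, so Corollary \ref{cor:forget} holds in this model too.

In both models $y\Lambda_j$ has colength $bN$ in $\Lambda_j$. A chain of type $(\rho,d)$ with period $c$ satisfies
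$$
y^c\Lambda_j\subseteq y^{c-1}\Lambda_{j+d}\subseteq\dots\subseteq\Lambda_{j+cd}=x^d\Lambda_j .
$$
Comparing colengths, we see that there are no chains of slope greater than $b/a$. If the slope equals $b/a$, say $(c,d)=(ae,be)$, then $y\Lambda_j=\Lambda_{j+d}$ for all $j$. By (\ref{eq:step}), the conditions on $x$ and $y$ then become $w\Lambda_j=\Lambda_j$ and $u\Lambda_j=\Lambda_{j+e}$. In particular $\rho$ must be $\sigma^a$, the $a$-fold repetition of a list $\sigma$ with $e$ entries.

Let $\Phi\in\Sym_n$ and $\Phi'\in\Sym_N$ be the functions in which $z^\rho$ and $z^\sigma$ have the coefficients $\langle\rho,0\rangle$ and $\langle\sigma^a,be\rangle$, respectively. In the ring model, the chains of slope $b/a$ are the chains of slope $0$ for $(R',u)$. Let $S_f$ be the substitution $z_j\mapsto z_j^f$. Comparing the Haar measures for $R$ and $R'$ gives
\begin{equation}\label{eq:ringmodel}
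\Phi=\Phi_r(R,x),\qquad \Phi'=[R':R]^{-r^2}\,S_f\,\Phi_r(R',u).
\end{equation}
In the matrix model, the matrices with $y\Lambda_j=\Lambda_{j+d}$ form one coset of the stabilizer. So every $\langle\sigma^a,be\rangle$ equals $1$, and $\Phi'$ is the complete symmetric function $h_N$.

\begin{theorem}\label{thm:linear}
There is a linear map $\mathcal T:\Sym_N\to\Sym_{aN}$, depending only on $k,a,b,N$, such that $\Phi=\mathcal T(\Phi')$ in the matrix model and in every ring model.
\end{theorem}

We need a lemma from the theory of Hall algebras of cyclic quivers; its first part is well known. Let $W$ be a finite $k$-vector space graded by $\Z/c$, and consider the operators $X$ on $W$ of degree $d$. A function of $X$ is \emph{invariant} if graded changes of basis preserve it. A flag $W=U^0\supseteq\dots\supseteq U^m=0$ of graded subspaces is \emph{strict} if $XU^i\subseteq U^{i+1}$ for all $i<m$, and \emph{stable} if $XU^i\subseteq U^i$ for all $i$. A \emph{strict count} is the number of strict flags with prescribed graded dimensions, regarded as a function of $X$. A \emph{stable count} is defined in the same way.

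\begin{lemma}\label{lem:span}
{\rm (a)} Every invariant function supported on nilpotent operators is a linear combination of strict counts.

{\rm (b)} Let $\varphi$ be an invariant function that is a sum of indicator functions of linear spaces of operators. Suppose that each of these spaces contains all the operators that stabilize some graded flag. Then $\varphi$ is a linear combination of stable counts.
\end{lemma}

\begin{proof}
By the graded Jordan form, a nilpotent $X_0$ is determined up to conjugacy by the graded dimensions of the spaces $X_0^iW$. Take the strict count with these dimensions. Any strict flag for $X$ satisfies $X^iW\subseteq U^i$. So the count is $1$ on the class of $X_0$, and it is otherwise supported on nilpotent $X$ with a smaller value of $\sum_i\operatorname{rank}X^i$. Part (a) follows by triangularity.

For (b), apply the finite Fourier transform for the pairing $\operatorname{tr}(XX')$ between operators of degrees $d$ and $-d$. It sends the indicator of a subspace to a multiple of the indicator of its annihilator. The operators for which a given flag is stable and those for which it is strict are annihilators of each other. Hence the transform of $\varphi$ is supported on nilpotent operators. Expand it by (a) and transform back.
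\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Call a type \emph{good} if $\langle\rho,d\rangle$ is a linear combination of the coefficients of $\Phi'$ that is the same in all models. Types of slope at least $b/a$ are good. We must show that the types with $d=0$ are good.

The triangularity in Lemma \ref{lem:span}(a) also holds for modules over a discrete valuation ring. It writes each coefficient of $\fl(\Lambda_0/x\Lambda_0)$ as a combination of numbers of flags with $yU^i\subseteq U^{i+1}$, with coefficients that depend only on $q$ \cite[Ch.~II]{Mac}. These flags are chains with $d=1$. So it suffices to treat the types with $d\ge1$. For these the diagonals are killed by $x$ and $y$, and every $k$-subspace of a diagonal gives a lattice.

Let $(\rho,d)$ be such a type, with period $c$. Define $t_0=0$ and $t_{j+1}=t_j+\rho_{j\bmod c}$ for $j\in\Z$, and set $\eta(i)=t_{j+d}$ for $t_j\le i<t_{j+1}$. The function $\eta:\Z\to\Z$ is weakly increasing, with $\eta(i)>i$ and $\eta(i+n)=\eta(i)+n$. Choose a complete flag in each diagonal. This produces exactly the chains $\Gamma$ with diagonals of length one that satisfy
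\begin{equation}\label{eq:hess}
y\Gamma_i\subseteq\Gamma_{\eta(i)}\qquad(i\in\Z).
\end{equation}
Write $\langle\eta\rangle$ for their enumerator. It is $\langle\rho,d\rangle$ times a positive constant that depends only on $\rho$ and $k$. We may assume that $\eta(i)\le i+bN$ for all $i$, since otherwise there are no such chains.

The \emph{rotation number} $\rot(\eta)=\lim_m\eta^m(i)/(mn)$ does not depend on $i$. We have $\rot(\eta)\ge d/c$, because $\eta(t_j)\ge t_{j+d}$.

Now we choose new diagonals. Let $\dots<t'_0<t'_1<\cdots$ be the integers whose classes modulo $n$ are periodic under $\eta$, and let $c'\le n$ be the number of these classes. The map $\eta$ permutes the $t'_j$ and preserves their order. So $\eta(t'_j)=t'_{j+d'}$ for some $d'\ge1$, and $\rot(\eta)=d'/c'\le b/a$. Keep only the members $\Lambda'_j=\Gamma_{t'_j}$. The original lattice $\Lambda_0$ may well be among those deleted, which Corollary \ref{cor:forget} allows.

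The chain $\Lambda'$ has some type $(\rho',d')$. Its diagonals, identified periodically by $x$, form a space $W$ graded by $\Z/c'$, on which $y$ induces an operator $X$ of degree $d'$. If $t'_j<i<t'_{j+1}$, then $t'_{j+d'}\le\eta(i)\le t'_{j+d'+1}$. So (\ref{eq:hess}) is a condition on $X$ and on the complete flags in $W$ alone. Hence $\langle\eta\rangle=\langle\varphi\rangle$, where $\varphi(X)$ counts the complete flags that satisfy it. The function $\varphi$ is invariant and depends only on $\eta$ and $k$.

Suppose first that $d'/c'=b/a$. Since $\eta(i)\le i+bN$, we must have $t'_{j+d'}=t'_j+bN$. Given complete flags in the diagonals, let $U^i$ be the sum of their members of codimension $i$, taken to be zero when $i$ is too large. Every $X$ that stabilizes $(U^i)$ satisfies (\ref{eq:hess}). By Lemma \ref{lem:span}(b), $\varphi$ is a combination of stable counts. A chain $\Lambda'$ with a stable flag of $m$ steps is the same as a chain with period $c'm$ and shift $d'm$. Its slope is $b/a$, so $(\rho,d)$ is good.

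Suppose next that $d'/c'<b/a$. Then the powers of $y^{c'}/x^{d'}$ tend to zero, so $X$ is nilpotent. By Lemma \ref{lem:span}(a), we may replace $\varphi$ by a combination of strict counts. A chain $\Lambda'$ with a strict flag of $m$ steps is the same as a chain with period $c'm$ and shift $d'm+1$. Its slope, and hence its rotation number, is larger than $d'/c'$. Only finitely many fractions in $(0,b/a]$ have denominator at most $n$. So descending induction on the rotation number shows that $(\rho,d)$ is good.
\end{proof}

\section{Dyck paths from matrices}\label{sec:dyck}

We now identify $\mathcal T$. For a path $\pi$ of North and East steps, let $h_\pi$ be the product of $h_m$ over the lengths $m$ of its maximal runs of North steps. Let
$$
D_N=\sum_\pi q^{\area(\pi)}h_\pi,
$$
where $\pi$ runs over the paths from $(0,0)$ to $(bN,aN)$ that stay weakly above the line joining these points. Here $\area(\pi)$ is the number of full cells between $\pi$ and that line. Let $\phi=\phi_{a,b,q}$ be the ring endomorphism of $\Sym$ that sends $h_N$ to $D_N$.

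\begin{theorem}\label{thm:step}
In the ring model, let $N_0$ be the length of $R'/uR'$ as an $R$-module. Then
$$
q^{(a+b-1)N_0\binom r2}\,\Phi_r(R,x)=\phi\big(S_f\,\Phi_r(R',u)\big).
$$
\end{theorem}

The proof uses two lemmas on matrices. For $y\in\Mat_n(O)$, let $\fl(y)$ be the enumerator of flags in $k^n$ that are stable under $y \bmod x$. For $m\ge0$ and $n\ge1$, put
$$
B_{m,n}=\frac1{(q;q)_n}\int\fl(y)\,d^+y,
$$
where the integral is over the $y\in\Mat_n(O)$ whose determinant has valuation $m$. Define $A_{m,n}$ in the same way, but over the $y$ whose eigenvalues all have valuation $m/n$. The \emph{weight} of a path $\pi$ from $(0,0)$ to $(m,n)$ is $q^{j}h_\pi$, where $j$ is the number of cells of the rectangle that lie below $\pi$.

The first lemma is our counterpart of the schedule formula. It is a form of the count of juggling patterns by Ehrenborg and Readdy \cite{ER}.

\begin{lemma}\label{lem:all}
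$B_{m,n}$ is the total weight of the paths from $(0,0)$ to $(m,n)$ that begin with a North step.
\end{lemma}

\begin{proof}
Fix a periodic chain $\Lambda$ of $O$-lattices with diagonal lengths $\rho_0,\dots,\rho_{c-1}$. Passing to Haar measure and putting $\Lambda'=y\Lambda$, we see that the coefficient of $z^\rho$ in $q^{-mn}B_{m,n}$ counts the periodic chains $\Lambda'$ in which each $\Lambda'_j$ is a sublattice of $\Lambda_j$ of colength $m$.

For $0\le j<c$, choose $\rho_j$ vectors of $\Lambda_j$ that lift a basis of the $j$-th diagonal. As a representation of the cyclic quiver, with the inclusions as arrows, $\Lambda$ is the completed free representation on these vectors. So the chains $\Lambda'$ correspond to the isomorphism classes of nilpotent representations $(Q_j)$ of dimension $(m,\dots,m)$ equipped with $\rho_j$ vectors in each $Q_j$ that together generate. Such objects have no nontrivial automorphisms. By Nakayama's lemma, the vectors generate exactly when each map $Q_{j+1}\oplus k^{\rho_j}\to Q_j$ is onto.

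If we drop nilpotency, these $c$ surjections can be chosen independently. Their number, divided by $|\GL_m(k)|^c$, is the product of Gaussian coefficients $\prod_j\binom{m+\rho_j}{m}_{1/q}$. By Fitting's lemma, each representation splits uniquely into a nilpotent part and a part on which all arrows are invertible. The latter has some dimension $(e,\dots,e)$. Its vectors are arbitrary, so it contributes a factor $q^{-ne}$. Multiplying by $q^{mn}$ gives
$$
[z^\rho]\sum_{e=0}^mB_{m-e,n}=\prod_j\binom{m+\rho_j}{m}_q=[z^\rho]\sum_{n_0+\dots+n_m=n}\ \prod_{i=0}^mq^{in_i}h_{n_i}.
$$
The last sum is the total weight of all paths to $(m,n)$. Those that begin with an East step give the same sum for $m-1$, and we subtract.
\end{proof}

\begin{lemma}\label{lem:dyck}
$A_{m,n}$ is the total weight of the paths from $(0,0)$ to $(m,n)$ that stay weakly above the line joining these points.
\end{lemma}

\begin{proof}
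We claim that
\begin{equation}\label{eq:newton}
B_{m,n}=\sum q^{\sum_{i<j}m_in_j}\prod_iA_{m_i,n_i},
\end{equation}
summed over all decompositions $(m,n)=\sum_i(m_i,n_i)$ with $n_i\ge1$ and $m_1/n_1<m_2/n_2<\cdots$.

Sort the matrices by the valuations of their eigenvalues. The eigenvalues of smallest valuation $m_1/n_1$ belong to a unique invariant subspace of $K^n$, of dimension $n_1$. Put $n'=n-n_1$. Conjugating by $\GL_n(O)$ brings $y$ to the form $\left(\begin{smallmatrix}y_1&C\\0&y'\end{smallmatrix}\right)$. We change variables from $y$ to the subspace and $(y_1,y',C)$. The Grassmannian has volume $(q;q)_n/((q;q)_{n_1}(q;q)_{n'})$. The Jacobian is the resultant of the characteristic polynomials of $y_1$ and $y'$, whose absolute value is $q^{m_1n'}$.

Moreover, the average of $\fl(y)$ over $C$ is $\fl(y_1)\fl(y')$. To see this, fix stable flags for $y_1$ and $y'$. The flags of $k^n$ that induce them are parametrized by the quotient of $\Hom(k^{n'},k^{n_1})$ by the maps that respect the two flags. Each one is stable for exactly one value of $C$ in that same quotient, so on average one of them is stable. Now (\ref{eq:newton}) follows by induction on the number of slopes.

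The path enumerators also satisfy (\ref{eq:newton}). Cut a path that begins with a North step at the vertices of its lower convex hull. Read from last to first, the pieces are arbitrary paths above segments $(m_i,n_i)$ with increasing $m_i/n_i$. The rectangles between them account for the power of $q$. No two vertical runs merge, since every piece ends with an East step, except possibly the last. By Lemma \ref{lem:all} the left sides agree, and (\ref{eq:newton}) determines $A_{m,n}$ by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
The $bN\times aN$ rectangle has
$$
\delta(N)=\tfrac12\big(abN^2-(a+b-1)N\big)
$$
full cells above its diagonal. In the matrix model $\Phi=q^{-abN^2}A_{bN,aN}$, which is $q^{-\delta(N)}D_N$ by Lemma \ref{lem:dyck}. Let $\phi^*$ be the linear map that equals $q^{\delta(N)}\mathcal T$ on each $\Sym_N$. Since $\Phi'=h_N$, Theorem \ref{thm:linear} gives $\phi^*(h_N)=D_N$.

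Next we check that $R'/R$ has length $\delta(N_0)$ in the ring model. Suppose that $a\le b$; the other case is symmetric. For large $j$ we have $(x,y)^j=x^jR[y/x]$, and this has colength $aN_0j$ in $R[y/x]$. Its colength in $R=P/(F)$ is $ej-\binom e2$, where $e$ is the order of $F$. So $e=aN_0$, and $R[y/x]/R$ has length $\binom{aN_0}2$. If $a=b=1$, then $R[y/x]=R'$ and we are done. Otherwise $R[y/x]$ is planar with residue field $k$ and generators $x$, $y/x$. It has the same ring $R'$, with $(a,b)$ replaced by $(a,b-a)$. This replacement lowers $\delta(N_0)$ by $\binom{aN_0}2$, so induction on $a+b$ proves the claim.

We have $N=rN_0$ and $\delta(rN_0)-r^2\delta(N_0)=(a+b-1)N_0\binom r2$. Hence (\ref{eq:ringmodel}) and Theorem \ref{thm:linear} give the desired formula with $\phi^*$ in place of $\phi$.

It remains to show that $\phi^*(h_{N_1}\cdots h_{N_m})=\phi^*(h_{N_1})\cdots\phi^*(h_{N_m})$. Take
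$$
R'=k[[u,t]]\Big/\prod_{i=1}^m\big(u-t^{N_i}(1+t^i)\big),\qquad w=1+t.
$$
Define $x,y\in R'$ by (\ref{eq:step}), and let $R$ be the image of $k[[x,y]]$. Then $R'=R[u,w]$ is finite over $R$ and has the same total quotient ring. So $R$ and each of its branches $R_i$ is a ring model with $f=1$. The corresponding branch of $R'$ is $R'_i=k[[t]]$, and $\Phi_1(R'_i,u)=h_{N_i}/(1-q)$. Apply Lemma \ref{lem:branches} to $R'$ and to $R$, with $r=1$. We get
$$
\phi^*\Big(\prod_i\frac{h_{N_i}}{1-q}\Big)=\Phi_1(R,x)=\prod_i\Phi_1(R_i,x)=\prod_i\phi^*\Big(\frac{h_{N_i}}{1-q}\Big).
$$
Hence $\phi^*=\phi$.
\end{proof}

\section{Passing to Infinite Rank}\label{sec:limit}

To use Theorem \ref{thm:step}, we must follow the symmetric functions of a valuation ring back through the steps. Define
$$
\Psi_q(T)=\sum_{r\ge0}\psi_rT^r=\prod_{i,j\ge0}(1-q^iz_jT),
$$
and put $\psi_r=0$ for $r<0$. This series is determined by $\psi_0=1$ and
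\begin{equation}\label{eq:Psi}
\Psi_q(qT)=\Psi_q(T)\sum_{m\ge0}h_mT^m.
\end{equation}
The coefficients of $\fl(k^r)$ are Gaussian multinomials in $1/q$. Euler's expansion of $(z_jT;q)_\infty$ therefore shows that
\begin{equation}\label{eq:dvr}
\psi_r=(-1)^rq^{\binom r2}\frac{\fl(k^r)}{(q;q)_r}=(-1)^rq^{\binom r2}\Phi_r(R,x)
\end{equation}
when $R$ is a valuation ring with uniformizer $x$.

Let $\Z^a_0$ be the set of integer vectors $m=(m_0,\dots,m_{a-1})$ with sum zero. For any $m\in\Z^a$, let $\epsilon_b(m)$ be the sign of the map $i\mapsto i+bm_i$ on $\Z/a$ if this map is a permutation, and $0$ otherwise. Also let
$$
Q_b(m)=\frac1{2a}\sum_{i=0}^{a-1}\big(bm_i^2+2im_i\big).
$$

\begin{lemma}\label{lem:det}
For all $r\ge0$,
$$
\phi(\psi_r)=(-1)^{(a-1)r}q^{b\binom r2}\sum_{m\in\Z^a_0}\epsilon_b(m)\,q^{Q_b(m)}\prod_{i=0}^{a-1}\psi_{r+m_i}.
$$
\end{lemma}

\begin{proof}
Give the point $(i,j)$ the level $bj-ai$. A \emph{move} consists of $e\ge0$ North steps followed by one East step. It leads from a level $l$ to $l'=l+be-a$, and we give it the weight $\xi^aq^{l'/b}h_e$, where $\xi$ is a formal variable. A path counted by $D_N$ is a sequence of $bN$ moves from level $0$ to level $0$ through nonnegative levels. Each move adds $\lfloor l'/b\rfloor$ to the area, and the levels $l'$ cover each residue modulo $b$ exactly $N$ times. So the total weight of these sequences is
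$$
D(T)=\sum_{N\ge0}D_NT^N,\qquad\text{where } T=\xi^{ab}q^{(b-1)/2}.
$$

Consider the recurrence
\begin{equation}\label{eq:rec}
g_l=\sum_{e\ge0}\xi^aq^{(l+be-a)/b}h_e\,g_{l+be-a}.
\end{equation}
Let $\chi_l=\xi^lq^{l(l-a)/(2ab)}$, so that $\chi_l=\xi^aq^{(l-a)/b}\chi_{l-a}$. Let $J_l$ be the row vector, indexed by $c\in\Z/a$, with entries
$$
J_l(c)=\sum_{j\ge0,\ l+bj\equiv c}q^j\psi_j\,\chi_{l+bj}.
$$
Each entry solves (\ref{eq:rec}). Indeed the right side becomes the sum of $h_e\psi_j\chi_{l+b(e+j)}$ over $l+b(e+j)\equiv c$, and $\sum_{e+j=i}h_e\psi_j=q^i\psi_i$ by (\ref{eq:Psi}).

Let $C_l=\det(J_l,\dots,J_{l+a-1})$. The solution $g_l=\det(J_{1-a},\dots,J_{-1},J_l)$ vanishes for $-a<l<0$, and it has $g_0=C_{1-a}$ and $g_{-a}=(-1)^{a-1}C_{-a}$. Iterate (\ref{eq:rec}) from level $0$, stopping as soon as a move ends at a level $l\le0$. This converges as a Laurent series in $\xi$. The level $-a$ can be reached only by a first move with $e=0$, and the first returns to level $0$ have total weight $1-1/D(T)$. Therefore
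\begin{equation}\label{eq:cas}
C_{1-a}=(-1)^{a-1}\xi^aq^{-a/b}\,D(T)\,C_{-a}.
\end{equation}

The term of $C_l$ of lowest order in $\xi$ is $\pm\chi_l\cdots\chi_{l+a-1}$. Dividing by it gives
$$
\overline C_l=\sum_{j_0,\dots,j_{a-1}\ge0}\epsilon_b(j)\prod_{i=0}^{a-1}q^{j_i}\psi_{j_i}\,\xi^{bj_i}\,q^{j_i(2l+2i-a+bj_i)/(2a)}.
$$
If $\epsilon_b(j)\neq0$, then $\sum_i j_i=ar$ for some $r$, and the term is a multiple of $T^r$. Shifting $l$ to $l+1$ multiplies this term by $q^r$. Hence $\overline C_{l+1}(T)=\overline C_l(qT)$, and (\ref{eq:cas}) becomes $\overline C_{-a}(qT)=D(T)\overline C_{-a}(T)$. Comparing with the image of (\ref{eq:Psi}) under $\phi$, we get $\overline C_{-a}=\phi(\Psi_q)$.

Finally, put $l=-a$ and $j_i=r+m_i$. The power of $q$ in the coefficient of $T^r$ is $b\binom r2+Q_b(m)$. Also $\epsilon_b(j)=(-1)^{(a-1)br}\epsilon_b(m)$, and $b$ is odd when $a$ is even.
\end{proof}

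We record the effect of a step by two operations on sequences $v=(v_r)$, where $v_r=0$ for $r<0$. With $\zeta=e^{2\pi i/f}$, let
\begin{align*}
(\mathcal B_{a,\nu,q}\,v)_r&=\sum_{m\in\Z^a_0}\epsilon_\nu(m)\,q^{Q_\nu(m)}\prod_{j=0}^{a-1}v_{r+m_j},\\
(\mathcal C_{f,p}\,v)_r&=\sum_{m\in\Z^f_0}\ \prod_{j=0}^{f-1}\zeta^{jm_j}p^{m_j^2/2}\,v_{r+m_j}.
\end{align*}

\begin{theorem}\label{thm:finite}
Let $R$ be a planar domain with steps of types $(a_i,b_i,f_i)$ for $1\le i\le s$. Put $v^{(0)}_r=1/(q;q)_r$ and
$$
v^{(i)}=\mathcal C_{f_i,p_i}\,\mathcal B_{a_i,\nu_i,q_{i-1}}\,v^{(i-1)}.
$$
Then $Z_r(R)=v^{(s)}_r$ for all $r\ge1$.
\end{theorem}

\begin{proof}
Let $\kappa_0:\Sym\to\mathbb C$ be evaluation at $(1,0,0,\dots)$, and let $\kappa_i=\kappa_{i-1}\circ\phi_{a_i,b_i,q_{i-1}}\circ S_{f_i}$. These are ring homomorphisms. We claim that
\begin{equation}\label{eq:claim}
\kappa_i\big(\Psi_{q_i}(T)\big)=\sum_r(-T)^r\,q_i^{\nu_i\binom r2}\,v^{(i)}_r.
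\end{equation}
For $i=0$ this is Euler's formula. Assume it for $i-1$. For $m\in\Z^a_0$ we have
$$
\sum_j\binom{r+m_j}2=a\binom r2+\frac12\sum_jm_j^2.
$$
Since $\nu_i=a_i\nu_{i-1}+b_i$, Lemma \ref{lem:det} shows that $\kappa_{i-1}\circ\phi_{a_i,b_i,q_{i-1}}$ sends $\Psi_{q_{i-1}}(T)$ to
$$
\sum_r(-T)^r\,p_i^{\binom r2}\,\big(\mathcal B_{a_i,\nu_i,q_{i-1}}v^{(i-1)}\big)_r.
$$
Now use the identity $S_f\Psi_{q^f}(T^f)=\prod_{j=0}^{f-1}\Psi_q(\zeta^jT)$ and take the coefficient of $T^{fr}$. The same formula for the binomial coefficients, together with $\prod_j(-\zeta^j)=-1$, gives (\ref{eq:claim}).

Let $(R_i,x_i)$ be the pair obtained after $i$ steps. The valuation of $x_i$ is $a_{i+1}\cdots a_s$, so $1/|R_i/x_iR_i|=q_s^{a_{i+1}\cdots a_s}$. This is the number $q^{N_0}$ in Theorem \ref{thm:step} for the $i$-th step. Apply (\ref{eq:dvr}) to $R_s$ and then apply Theorem \ref{thm:step} $s$ times. The coefficient of $(-T)^r$ in $\kappa_s(\Psi_{q_s})$ comes out as $q_s^{\nu\binom r2}Z_r(R)$, where
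$$
\nu=1+\sum_{i=1}^s(a_i+b_i-1)\,a_{i+1}\cdots a_s=\nu_s.
$$
Comparing with (\ref{eq:claim}) finishes the proof.
\end{proof}

For example, the cusp has $Z_1=(1+q)/(1-q)$ and $Z_2=(1+q+q^2+q^4)/(q;q)_2$. For the ring $R=k[[t^4,t^6+t^7]]$ of the introduction, one more step gives $Z_1(R)=Z_1^2-(q^5+q^6)Z_2$, that is,
$$
(1-q)Z_1(R)=1+3q+4q^2+4q^3+4q^4+3q^5+2q^6+q^7+q^8.
$$
These coefficients agree with the Betti numbers of the Jacobian factor computed by Piontkowski \cite{Pio}.

To take the limit we use Macdonald's identity for the affine root system of type $A$ \cite{MacAff}. For $a=2$ it is Jacobi's triple product.

\begin{theorem}[Macdonald]\label{thm:macd}
For $|p|<1$ and nonzero $X_0,\dots,X_{a-1}$,
$$
\sum_{m\in\Z^a_0}\epsilon_1(m)\,p^{Q_1(m)}\prod_jX_j^{m_j}=(p;p)_\infty^{a-1}\prod_{i<j}\theta(X_i/X_j;p).
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $v_r\to\mu$. The coefficients in $\mathcal B$ and $\mathcal C$ are absolutely summable. By dominated convergence, $(\mathcal B_{a,\nu,q}v)_r$ and $(\mathcal C_{f,p}v)_r$ tend to $\mu^a$ and $\mu^f$ times the sums of these coefficients.

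For $\mathcal B$, note that $\nu$ is prime to $a$. Let $\lambda_j=\lfloor j\nu/a\rfloor$, so that $\tau(j)=j\nu-a\lambda_j$ is a permutation of $\{0,\dots,a-1\}$. Put $m'_j=m_{\tau(j)}$. Multiplication by $\nu$ conjugates $j\mapsto j+m'_j$ into $i\mapsto i+\nu m_i$. Hence
$$
\epsilon_\nu(m)=\epsilon_1(m'),\qquad Q_\nu(m)=\nu\,Q_1(m')-\sum_j\lambda_jm'_j.
$$
Theorem \ref{thm:macd}, with $p=q^\nu$ and $X_j=q^{-\lambda_j}$, shows that the sum is $\Pi_{a,\nu}(q)$.

For $\mathcal C$, the triple product shows that the sum is the constant term in $T$ of
$$
\prod_{j=0}^{f-1}(p;p)_\infty\,\theta(\zeta^jT;p)=(p;p)_\infty^f\,\theta(T^f;p^f).
$$
This constant term is $(p;p)_\infty^f/(p^f;p^f)_\infty$.

By induction $v^{(i)}_r\to\mu_i$. Theorem \ref{thm:finite} and Lemma \ref{lem:limit} now give the mass of a domain, and Lemma \ref{lem:branches} gives the product over branches.
\end{proof}

We close with three consequences.

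\begin{corollary}
Conjecture \ref{conj:HJO} holds.
\end{corollary}

\begin{proof}
We may assume $a>1$. There is one step, of type $(a,b,1)$, so the mass is $\Pi_{a,a+b}(q)/(q;q)_\infty^a$. If $a+b$ divides $i$, then $1-q^i$ occurs $a-1$ times in $\Pi_{a,a+b}(q)$. Otherwise it occurs once for each ordered pair $(j,j')$ with $\lambda_j-\lambda_{j'}\equiv i$ modulo $a+b$. Multiplication by $-a$ takes the $\lambda_j$ to the interval $\{0,\dots,a-1\}$ of $\Z/(a+b)$. So there are $a-\min(a,b,\|ai\|)$ such pairs.
\end{proof}

\begin{corollary}
For every planar ring $R$, the product for $\mass(R)/\mass(\widetilde R)$, regarded as a function of $q=e^{2\pi i\tau}$, is a rational power of $q$ times a modular function of weight zero.
\end{corollary}

\begin{proof}
Up to rational powers of $q$, each $(q^\nu;q^\nu)_\infty$ is a Dedekind eta function, of weight $1/2$, and each $\theta(q^j;q^\nu)$ with $0<j<\nu$ is a Siegel function, of weight $0$. By induction every $\mu_i$ has weight $-1/2$. So does Hall's product for each factor of $\widetilde R$.
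\end{proof}

\begin{corollary}
Let $F\in k[x,y]$ be absolutely irreducible, and let $c_n$ be the number of pairs $A,B\in\Mat_n(k)$ with $AB=BA$ and $F(A,B)=0$. Let $\mathcal Z(T)$ be the zeta function of the smooth locus of the affine curve $F=0$. Then
$$
\lim_{n\to\infty}\frac{c_n}{|\GL_n(k)|}=\Big((1-T)\,\mathcal Z(qT)\Big)\Big|_{T=1}\ \prod_{j\ge2}\mathcal Z(q^j)\ \prod_R\mass(R),
$$
where $R$ runs over the completed local rings at the singular points. Each factor $\mass(R)$ is given by Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
The series $\sum_nc_nT^n/|\GL_n(k)|$ is the sum of $T^{\dim M}/|\Aut M|$ over the finite modules over $k[x,y]/(F)$. It factors over the closed points of the curve. The smooth points contribute $\prod_{j\ge1}\mathcal Z(q^jT)$ by \cite{CL}, and after multiplication by $1-T$ this is holomorphic for $|T|<1/q$. The factor of a singular point has nonnegative coefficients, and their sum $\mass(R)$ is finite by Theorem \ref{thm:main}. Hence $1-T$ times the whole series converges absolutely at $T=1$, to the right side above. Its partial sums there are the numbers $c_n/|\GL_n(k)|$.
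\end{proof}

\end{document}
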